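\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathcal Z}
\newcommand{\A}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\U}{\mathcal U}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\begin{frontmatter}
\title{Maximality and tightness for\\ $\Z$-stable $C^*$-algebras and $\mathrm{II}_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

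\begin{abstract}
We show that every unital embedding between simple separable $\Z$-stable $C^*$-algebras is asymptotically unitarily equivalent to one whose image is a maximal $C^*$-subalgebra, and even a maximal closed bimodule. In particular, the Jiang--Su algebra is a maximal subalgebra of every such algebra. We then determine the separable $\mathrm{II}_1$ factors $M$ with the analogous property. There is a hyperfinite subfactor $R\subset M$ with $L^2(M)\ominus L^2(R)$ irreducible if and only if $M$ is weakly thin in the sense of Ge and Popa, and this happens if and only if $M$ is tight in the sense of Popa. As a consequence, every separable $\mathrm{II}_1$ factor with a Cartan subalgebra or with property $\Gamma$ is tight and has a hyperfinite subfactor as a maximal von Neumann subalgebra.
\end{abstract}
\end{frontmatter}

\section{Introduction}

Maximal subalgebras of operator algebras are usually found through Galois correspondences \cite{ILP98,Izu02,Suz20}. One starts from a group or a dynamical system with no intermediate objects and accepts whichever pair of algebras it produces. This paper is about the inverse problem: when both algebras are prescribed, can the first be placed inside the second as a maximal subalgebra?

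Our starting point is the work of Oyetunbi and Yang \cite{OY25} on the Cuntz algebra $\mathcal O_2$ inside the $2$-adic ring $C^*$-algebra $\mathcal Q_2$, which addresses \cite[Question 9.1]{ACR21}. Their first theorem asserts that the canonical copy of $\mathcal O_2$ is maximal. That assertion is not correct (see Remark \ref{R:Q2}), and we use none of their results. The closest general results are due to Suzuki and R{\o}rdam. Suzuki constructed endomorphisms with maximal image on simple $\mathcal O_\infty$-stable algebras \cite[Theorem 5.1]{Suz20}, and maximal inclusions between a given Kirchberg algebra and suitable non-nuclear algebras \cite{Suz22}. R{\o}rdam showed that an embedding between two prescribed UHF algebras can be chosen $C^*$-irreducible, meaning that all intermediate algebras are simple, and he suggested that the same holds for simple AF algebras \cite[Theorem 6.8, Remark 6.9]{Ror23}.

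For simple algebras that absorb the Jiang--Su algebra $\Z$, it turns out that there is no obstruction to maximality.

\begin{theo}[Theorem \ref{T:Cstar}]\label{T:A}
Let $A$ and $B$ be unital simple separable $\Z$-stable $C^*$-algebras. Every unital $^*$-homomorphism $A\to B$ is asymptotically unitarily equivalent to a non-surjective $^*$-homomorphism $\psi$ such that the only closed $\psi(A)$-subbimodules of $B$ are $0$, $\psi(A)$ and $B$. In particular, $\psi(A)$ is a maximal $C^*$-subalgebra of $B$.
\end{theo}

Neither nuclearity nor pure infiniteness is assumed, and the maps induced on $KK$-theory and on traces are preserved. Thus $\Z$ is a maximal subalgebra of every such $B$, R{\o}rdam's suggestion holds, and the canonical embedding $\mathcal O_2\to\mathcal Q_2$ can be deformed to a maximal one.

For $\mathrm{II}_1$ factors, Ge asked whether a non-hyperfinite factor can have a hyperfinite maximal subfactor \cite{Ge03}. Particular maximal subfactors can be built from groups and their actions \cite{Jia19,Suz20}. The counterpart of Theorem \ref{T:A} asks, for a prescribed factor $M$, for a hyperfinite subfactor $R$ such that the $R$-bimodule $L^2(M)\ominus L^2(R)$ is irreducible. Here there is an obstruction. Following Ge and Popa \cite{GP98}, $M$ is \emph{weakly thin} if $L^2(M)$ is finitely generated as a Hilbert bimodule over some pair of hyperfinite subalgebras. By free entropy, the free group factors are not weakly thin (\cite{GP98}; \cite[Theorem 2.9]{Pop21b}).

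The strongest property of this kind is Popa's \emph{tightness}: there are hyperfinite subfactors $R_0,R_1\subset M$ with $R_0\vee R_1^{\op}=\mathcal B(L^2(M))$. Examples arise from special constructions, such as symmetric enveloping algebras and factorizations of groups \cite[Section 3]{Pop21b}. Popa conjectured that all stably singly generated factors are tight \cite{Pop21a,Pop21b}. The announced solution of the generator problem \cite{OAI26} makes the free group factors counterexamples, and leaves open which factors are tight. We prove that the obstruction of Ge and Popa is the only one.

\begin{theo}[Theorem \ref{T:factor}]\label{T:B}
For a separable $\mathrm{II}_1$ factor $M$, the following are equivalent.
\begin{enumerate}
\item[(i)] $M$ is weakly thin.
\item[(ii)] $L^2(M)$ has no coarse part over some pair of hyperfinite subfactors.
\item[(iii)] $M$ is tight.
\item[(iv)] There is a hyperfinite subfactor $R\subsetneq M$ such that $L^2(M)\ominus L^2(R)$ is an irreducible $R$-bimodule.
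\end{enumerate}
A subfactor as in \textup{(iv)} is a maximal von Neumann subalgebra of $M$.
\end{theo}

The implication (ii)$\Rightarrow$(iii) confirms the type I case of a suggestion in \cite[Remark 2.8.2$^\circ$]{Pop21b}. The theorem applies to all group measure space factors of free ergodic probability measure preserving actions, and to all McDuff factors.

\begin{cor}[Corollary \ref{C:examples}]
A separable $\mathrm{II}_1$ factor with a Cartan subalgebra or with property $\Gamma$ is tight, and it contains the hyperfinite $\mathrm{II}_1$ factor as a maximal von Neumann subalgebra.
\end{cor}

Both theorems concern uncountably many elements, while a recursive construction can treat only countably many. Our approach is to prove one-step estimates with universal constants, which survive passage to limits. For Theorem \ref{T:A}, a small rotation makes a fixed multiple of a prescribed unitary appear as a coefficient of a prescribed element. For Theorem \ref{T:B}, we first show that for a generic pair of hyperfinite subfactors, a nonzero coarse part of multiplicity at most one would force $M$ to be amenable. A second-order perturbation then links any two vectors by a definite amount.

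Several ideas come from earlier work. Lemma \ref{L:lift} is a variant of the arguments behind Voiculescu's absorption theorem and the homogeneity theorem of Kishimoto, Ozawa and Sakai \cite{KOS03}. The recursive construction of hyperfinite subfactors is Popa's method \cite{Pop81,Pop21a}, and we rely on his free independence theorem \cite{Pop14}. Combining that theorem with small unitary perturbations and Baire category is in the spirit of \cite{OAI26}, although no result of that paper is used.

\section{Preliminaries and notations}

This section collects the facts we quote. Inclusions are unital, tensor products of $C^*$-algebras are minimal, and we write $b$ for $b\otimes1$. An element $b\in B$ acts diagonally on rectangular matrices over $B$, so that $x^*by=\sum_ix_i^*by_i$ for columns $x$ and $y$.

\subsection{The Jiang--Su algebra and excision}

Two $^*$-homomorphisms $\varphi,\psi:A\to B$ are \emph{asymptotically unitarily equivalent} if $u_t\varphi(a)u_t^*\to\psi(a)$ for all $a\in A$, for some norm continuous path $(u_t)_{t\ge0}$ in $\U(B)$. We use three properties of $\Z$.
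\begin{enumerate}
\item[(Z1)] $\Z$ is unital and simple, and $\Z\cong\Z\otimes\Z\cong\Z^{\otimes\infty}$ \cite{JS99}.
\item[(Z2)] $\Z$ contains every prime dimension drop algebra unitally \cite{JS99,Ror04}. Hence it contains $I_k\coloneqq\{f\in C([0,1],M_k):f(0)\in\mathbb C1\}$ for each $k$.
\item[(Z3)] Any two unital $^*$-homomorphisms $\Z\to\Z\otimes\Z$ are asymptotically unitarily equivalent \cite[Theorem 2.2]{DW09}. Hence, for unital $\Z$-stable $A$, some isomorphism $A\to A\otimes\Z$ is asymptotically unitarily equivalent to $a\mapsto a\otimes1$.
\end{enumerate}

\begin{lem}\label{L:column}
Let $\rho$ be a state on a unital simple infinite-dimensional $C^*$-algebra $A$, let $G\subset A$ be finite, and let $\delta>0$. There is a column $x$ over $A$ with $x^*x=1$ and $\|x^*ax-\rho(a)1\|<\delta$ for $a\in G$.
\end{lem}

\begin{proof}
By Glimm's lemma \cite[Lemma 1.4.11]{BO08}, we may assume that $\rho$ is pure. Given $\gamma>0$, the Akemann--Anderson--Pedersen excision theorem \cite[Theorem 1.4.10]{BO08} provides a positive $e$ of norm one with $\|eae-\rho(a)e^2\|<\gamma$ for $a\in G$. Let $f\geq0$ be continuous on $[0,1]$, supported in $[1-\gamma,1]$, with $f(1)=1$. By simplicity, $\sum_iy_i^*f(e)^2y_i=1$ for finitely many $y_i\in A$. The column $x=(f(e)y_i)_i$ satisfies $x^*x=1$ and $\|ex-x\|\le\gamma$, so it works for small $\gamma$.
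\end{proof}

\subsection{Bimodules over hyperfinite subfactors}

Apart from ultrapowers, all $\mathrm{II}_1$ factors have separable predual, and $\tau$ denotes the trace. A \emph{dyadic subfactor} of $M$ is a subfactor $D\cong M_{2^n}$ with $n\ge0$. We call $N=D'\cap M$ a \emph{dyadic corner}, and we identify $M=D\otimes N$. For dyadic subfactors $D_0$ and $D_1$, the matrix algebra $D_0\otimes D_1^{\op}$ acts on $L^2(M)$ by $(a\otimes b)\zeta=a\zeta b$. Note that $D\otimes D^{\op}=\mathcal B(L^2(D))$.

Let $\A=\overline{\bigcup_n\A_n}$ be the CAR algebra, where $\A_n=M_{2^n}$. Put $\CC=\A\otimes\A^{\op}$ and $\CC_n=\A_n\otimes\A_n^{\op}$. Let $Q$ be the $\mathrm{II}_1$ factor generated by $\CC$ in the GNS representation of its trace $\tr$. A \emph{pair} $\theta=(\theta_0,\theta_1)$ consists of two unital embeddings $\A\to M$. It defines a representation of $\CC$ on $L^2(M)$, with vector functionals, by
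\[
\pi_\theta(a\otimes b)\zeta=\theta_0(a)\zeta\theta_1(b),\qquad
\sigma_{\theta,\zeta}=\langle\pi_\theta(\cdot)\zeta,\zeta\rangle .
\]
Conjugating $\theta_0$ and $\theta_1$ by two unitaries of $M$ does not change the unitary equivalence class of $\pi_\theta$.

The \emph{coarse part} is the set of $\zeta$ for which $\sigma_{\theta,\zeta}$ extends to a normal functional on $Q$. It is the range of a central projection of $\pi_\theta(\CC)''$. It is also a normal $Q$-module, whose dimension is called its \emph{multiplicity}. It depends only on the subfactors $R_i=\theta_i(\A)''$, and every pair of hyperfinite subfactors arises in this way.

\begin{theo}[{\cite{Con76}; \cite[Lemma 2.2]{Haa85}}]\label{T:Connes}
A $\mathrm{II}_1$ factor $N$ is hyperfinite if $\|\frac1L\sum_{i=1}^Lw_i\otimes\overline{w_i}\|_{\min}=1$ for all finite families $w_1,\dots,w_L\in\U(N)$.
\end{theo}

\subsection{Free independence}

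\begin{theo}[{\cite{Pop81}; \cite[Theorem 0.1]{Pop14}}]\label{T:Popa}
Every $\mathrm{II}_1$ factor $N$ has a hyperfinite subfactor with trivial relative commutant. If $R\subset N$ is any subfactor with $R'\cap N=\mathbb C$, then every separable von Neumann subalgebra of $N^\omega$ is free from some diffuse abelian subalgebra of $R^\omega$.
\end{theo}

Applying this repeatedly, we find in $R^\omega$ arbitrarily large finite $^*$-free families $(c_j)_{j\in J}$ of circular elements of variance one that are $^*$-free from $N$.

\begin{lem}\label{L:circular}
Such a family has the following properties.
\begin{enumerate}
\item[(i)] For all $x_j\in N\otimes M_r$,
\[
\Big\|\sum_jc_jx_j\Big\|\le\Big\|\sum_jx_j^*x_j\Big\|^{1/2}+\Big\|\sum_j(\tau\otimes\id)(x_jx_j^*)\Big\|^{1/2}.
\]
\item[(ii)] If $x$ and $y$ lie in the $^*$-algebra generated by $N$ and the $c_l$ with $l\ne i,j$, then $\tau(c_jx)=0$ and $\tau(c_i^*xc_jy)=\delta_{ij}\tau(x)\tau(y)$.
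\end{enumerate}
\end{lem}

\begin{proof}
Take the reduced free product of $N$ with the algebra of creation operators on a full Fock space. There the joint distribution is realized by $c_j=\ell_j+m_j^*$, where the $\ell_j$ and $m_j$ are creation operators of orthonormal vectors \cite{VDN92}. Norms in this model dominate those in $N^\omega$, since $\tau$ is faithful. For $x\in N$ we have $\ell_i^*x\ell_j=m_i^*xm_j=\delta_{ij}\tau(x)1$. Hence the two summands in (i) are the norms of $\sum_j\ell_jx_j$ and $\sum_jm_j^*x_j$. Part (ii) follows from the same model, after adjoining the $c_l$ with $l\neq i,j$ to $N$.
\end{proof}

\section{Maximal subalgebras of $\Z$-stable $C^*$-algebras}

In this section we prove Theorem \ref{T:A}. The first step is to implement a rotation of given columns by a unitary that almost commutes with a finite set.

\begin{lem}\label{L:lift}
Let $\rho$ be a state on a unital $C^*$-algebra $A$, let $F\subset A$ be finite, and let $\eps>0$. There are a finite set $G\subset A$ and $\delta>0$ with the following property. Let $A\subset B$ be any inclusion, let $X\in M_{k,m}(B)$ satisfy
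\begin{equation}\label{E:excise}
X^*X=1,\qquad\|X^*aX-\rho(a)1\|<\delta\quad(a\in G),
\end{equation}
and let $K\in M_m(B)$ be self-adjoint with $\|K\|\le2$. Then some self-adjoint $H\in M_k(B)$ satisfies
\[
\|H\|\le\|K\|,\qquad\|[H,a]\|<\eps\quad(a\in F),\qquad\|e^{iH}X-Xe^{iK}\|<\eps.
\]
\end{lem}

\begin{proof}
Assume $1\in F=F^*$, and let $(\pi,\mathcal H,\Omega)$ be the GNS triple of $\rho$. The finite-rank projections whose ranges contain $\Omega$ and lie in $\pi(A)\Omega$ form an approximate unit for the compact operators. So some convex combination $T$ of them satisfies $\|[T,\pi(a)]\|<\eps/4$ for $a\in F$. Note that $T\Omega=\Omega$.

Choose $a_1=1,a_2,\dots,a_r\in A$ such that the vectors $\pi(a_i)\Omega$ form an orthonormal basis of $\operatorname{span}\pi(F)T\mathcal H$. For $a\in F$, we regard $T$, $\pi(a)T$ and $T\pi(a)$ as $r\times r$ matrices. Put
\[
G=\{(aa_i)^*a'a_j:a,a'\in F,\ 1\le i,j\le r\},\qquad W=(a_1X,\dots,a_rX).
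\]
Below, $o(1)$ denotes an error that tends to zero with $\delta$, uniformly in $B$, $X$ and $K$. By \eqref{E:excise}, $W^*W=1+o(1)$. For $a\in F$, the $j$-th block of $aW(T\otimes1)-W(\pi(a)T\otimes1)$ is $xX$, where
\[
x=\sum_iT_{ij}aa_i-\sum_i(\pi(a)T)_{ij}a_i .
\]
Since $\pi(x)\Omega=0$ and $x^*x\in\operatorname{span}G$, we have $\|xX\|=o(1)$.

Set $H=\|W\|^{-2}W(T\otimes K)W^*$. Then $\|H\|\le\|K\|$, and
\[
[a,H]=W([\pi(a),T]\otimes K)W^*+o(1)\qquad(a\in F).
\]
As $X=W(\Omega\otimes1)$ and $T\Omega=\Omega$, we also have $HX=XK+o(1)$. Finally, $\|e^{iH}X-Xe^{iK}\|\le\|HX-XK\|$. Thus any sufficiently small $\delta$ works.
\end{proof}

Next, we replace the matrix amplification by a copy of $\Z$.

\begin{lem}\label{L:cone}
In the situation of Lemma \ref{L:lift}, there are a self-adjoint $h\in B\otimes\Z$, a state $\chi$ on $\Z$, and a matrix $\widehat X$ over $B\otimes\Z$ with $m$ columns, such that:
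\begin{enumerate}
\item[(i)] $\|h\|\le\|K\|$, $(\id\otimes\chi)(h^2)=0$, and $\|[h,a]\|<\eps$ for $a\in F$;
\item[(ii)] for all $b\in B$, we have $\widehat X^*b\widehat X=X^*bX$ and
\[
\|\widehat X^*e^{-ih}be^{ih}\widehat X-e^{-iK}X^*bXe^{iK}\|\le2\eps\|b\|;
\]
\item[(iii)] if a column of $X$ has entries in a subalgebra $C\subset B$, then the same column of $\widehat X$ has entries in $C\otimes\Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Embed $I_k\subset\Z$ by (Z2). Define $h\in B\otimes I_k$ by $h(t)=\min(2t,1)H$, and let $\chi$ extend evaluation at $0$. This gives (i).

Let $f\ge0$ be a nonzero continuous function supported in $[\frac12,1]$. As $\Z$ is simple, $\sum_jz_j^*(f^2e_{11})z_j=1$ for finitely many $z_j\in\Z$. Put
\[
\widehat X_{js}=\sum_{i=1}^kX_{is}\otimes(fe_{i1})z_j .
\]
Then (iii) is clear. If $Y\in B\otimes I_k$ is constant on $[\frac12,1]$, multiplying out gives $\widehat X^*Y\widehat X=(X^*Y(1)X)\otimes1$. Taking $Y=b$ and $Y=e^{-ih}be^{ih}$ gives (ii).
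\end{proof}

The next proposition is the inductive step. Its constants do not depend on the data.

\begin{prop}\label{P:step}
Let $A\subset B$ be an inclusion of unital simple infinite-dimensional $C^*$-algebras, let $F\subset A$ be finite, and let $\eps>0$. Suppose that $b\in B$ satisfies $\dist(b,A)>1$, and let $c\in\U(B)$. Then there are self-adjoint elements $h\in B\otimes\Z$ and $h'\in B\otimes\Z\otimes\Z$, states $\chi,\chi'$ on $\Z$, and columns $x,y$ over $A\otimes\Z\otimes\Z$, such that:
\begin{enumerate}
\item[(i)] $\|[h,a]\|<\eps$ and $\|[h',a]\|<\eps$ for $a\in F$;
\item[(ii)] $(\id\otimes\chi)(h^2)=0$ and $(\id\otimes\id\otimes\chi')(h'^2)=0$;
\item[(iii)] $\|x\|\|y\|\le11$ and $\|x^*w^*bwy-w^*cw\|<\frac14$, where $w=e^{ih}e^{ih'}$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume $11(4\|b\|+1)\eps<\frac1{20}$. By the Hahn--Banach theorem, there is a hermitian functional $g$ on $B$ with $\|g\|\le1$, $g|_A=0$ and $|g(b)|>\frac12$. Since $g(1)=0$, its Jordan decomposition is $g=\frac12\|g\|(\rho_+-\rho_-)$ for states $\rho_\pm$. These states have a common restriction $\rho$ to $A$, and the numbers $\lambda_\pm=\rho_\pm(b)$ satisfy $|\lambda_+-\lambda_-|>1$. Take $G$ and $\delta\le\eps$ from Lemma \ref{L:lift} for $(\rho,F,\eps)$.

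By Lemma \ref{L:column}, choose a column $x_0$ over $A$ for $(\rho,G,\delta)$, and columns $x_\pm$ over $B$ for $(\rho_\pm,G\cup\{b\},\delta)$. The block diagonal matrix $X=\operatorname{diag}(x_0,x_0,x_+,x_-)$ satisfies \eqref{E:excise}. Apply Lemma \ref{L:cone} with
\[
iK=\frac\pi2\begin{pmatrix}0&-1_2\\1_2&0\end{pmatrix}
\]
to obtain $h$, $\chi$ and $\widehat X$. Let $X_1$ consist of the first two columns of $\widehat X$, and put $b_1=e^{-ih}be^{ih}$ and $c_1=e^{-ih}ce^{ih}$. Then $X_1$ has entries in $A\otimes\Z$, it satisfies \eqref{E:excise}, and
\[
\|X_1^*b_1X_1-\operatorname{diag}(\lambda_+,\lambda_-)\|\le(2\|b\|+1)\eps .
\]

Now apply Lemma \ref{L:cone} to the inclusion $A\subset B\otimes\Z$, the matrix $X_1$, and
\[
iK'=\frac1{10}\begin{pmatrix}0&c_1\\-c_1^*&0\end{pmatrix}.
\]
We obtain $h'$ with $\|h'\|\le\frac1{10}$, a state $\chi'$, and two isometric columns $x,y_0$ over $A\otimes\Z\otimes\Z$. The $(1,2)$ entry of $e^{-iK'}\operatorname{diag}(\lambda_+,\lambda_-)e^{iK'}$ is $\mu c_1$, where
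\[
\mu=(\lambda_+-\lambda_-)\sin\tfrac1{10}\cos\tfrac1{10},\qquad|\mu|>\tfrac1{11}.
\]
Hence $\|x^*w^*bwy_0-\mu c_1\|\le(4\|b\|+1)\eps$. Also $\|w^*cw-c_1\|\le2\|h'\|\le\frac15$. So (iii) holds with $y=\mu^{-1}y_0$.
\end{proof}

\begin{theo}\label{T:Cstar}
Let $\varphi:A\to B$ be a unital $^*$-homomorphism between unital simple separable $\Z$-stable $C^*$-algebras. Then $\varphi$ is asymptotically unitarily equivalent to a non-surjective $^*$-homomorphism $\psi$ such that the only closed $\psi(A)$-subbimodules of $B$ are $0$, $\psi(A)$ and $B$.
\end{theo}

\begin{proof}
Put $A_0=\varphi(A)\otimes1\subsetneq B_0=B\otimes\Z$. For $1\le n\le\infty$, put $A_n=A_0\otimes\Z^{\otimes2n}$ and $B_n=B_0\otimes\Z^{\otimes2n}$. Choose a sequence $(b_n,c_n)\in B_{n-1}\times\U(B_{n-1})$ that is dense in $B_\infty\times\U(B_\infty)$.

We construct unitaries $v_0=1$ and $v_n=v_{n-1}e^{ih_n}e^{ih_n'}\in B_n$. Along the way, we choose $0<\eps_n\le2^{-n}$ and increasing finite sets $F_n\subset A_{n-1}$ with dense union in $A_\infty$. If $\dist(v_{n-1}^*b_nv_{n-1},A_{n-1})>1$, take $h_n,h_n',\chi_n,\chi_n'$ from Proposition \ref{P:step}, applied to $A_{n-1}\subset B_{n-1}$ and
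\[
F_n,\quad\eps_n,\quad v_{n-1}^*b_nv_{n-1},\quad v_{n-1}^*c_nv_{n-1}.
\]
Otherwise, take $h_n=h_n'=0$ and arbitrary states. In either case, one of the following holds when $\iota:A_\infty\to B_\infty$ is the map $\iota_n(a)=v_nav_n^*$:
\begin{enumerate}
\item[(a$_n$)] $\|b_n-\iota(a)\|<2$ for some $a\in A_n$;
\item[(b$_n$)] $\|\iota(x)^*b_n\iota(y)-c_n\|<\frac14$ for some columns $x,y$ over $A_n$ with $\|x\|\|y\|\le11$.
\end{enumerate}
Since $\|\iota_m(a)-\iota_{m-1}(a)\|\le2\eps_m$ for $a\in F_m$, the maps $\iota_m$ converge pointwise to an embedding $\iota$. We put the witnesses for (a$_n$) or (b$_n$) into $F_{n+1}$, and take the later $\eps_m$ so small that the strict inequality persists for $\iota$. The paths $t\mapsto v_{n-1}e^{ith_n}e^{ith_n'}$, $0\le t\le1$, show that $\iota$ is asymptotically unitarily equivalent to the inclusion map.

We check that $\iota$ is not surjective. Let $E:B_\infty\to B_0$ be the slice map of the state $\bigotimes_n(\chi_n\otimes\chi_n')$. Then $E(h_n^2)=E(h_n'^2)=0$. By the Cauchy--Schwarz inequality, $E$ vanishes on the left and on the right ideals generated by these elements, so $E(v_nxv_n^*)=E(x)$ for all $x$. Thus $E(\iota(A_\infty))\subset A_0\ne B_0=E(B_\infty)$.

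Let $\mathcal X\subset B_\infty$ be a closed $\iota(A_\infty)$-bimodule. If $\mathcal X\subset\iota(A_\infty)$, then it is an ideal, so it is $0$ or $\iota(A_\infty)$. Otherwise, pick $b\in\mathcal X$ with $\dist(b,\iota(A_\infty))=3$. Given $c\in\U(B_\infty)$, choose $n$ with $\|b-b_n\|<\frac1{100}$ and $\|c-c_n\|<\frac1{100}$. Then (a$_n$) fails, so (b$_n$) gives
\[
\dist(c,\mathcal X)\le\tfrac14+\tfrac{11}{100}+\tfrac1{100}<\tfrac12 .
\]
By the Russo--Dye theorem, the quotient map $B_\infty\to B_\infty/\mathcal X$ has norm at most $\frac12$. A nonzero quotient map has norm one, so $\mathcal X=B_\infty$.

Finally, (Z1) and (Z3) give isomorphisms $\alpha:A\to A_\infty$ and $\beta:B\to B_\infty$ that are asymptotically unitarily equivalent to $a\mapsto\varphi(a)\otimes1$ and $b\mapsto b\otimes1$. Then $\psi=\beta^{-1}\circ\iota\circ\alpha$ is as required.
\end{proof}

\begin{cor}\leavevmode
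\begin{enumerate}
\item[(i)] Every unital simple separable $\Z$-stable $C^*$-algebra contains $\Z$ as a maximal $C^*$-subalgebra.
\item[(ii)] For unital Kirchberg algebras $A$ and $B$, every class in $KK(A,B)$ taking $[1_A]$ to $[1_B]$ is induced by an embedding with maximal image. In particular, $\mathcal O_2$ embeds in $\mathcal Q_2$ as a maximal $C^*$-subalgebra.
\item[(iii)] The inclusion $\psi(A)\subset B$ of Theorem \ref{T:Cstar} has no conditional expectation, and every unitary of $B$ normalizing $\psi(A)$ belongs to $\psi(A)$.
\end{enumerate}
\end{cor}

\begin{proof}
For (i), start from $\Z\to B\otimes\Z\cong B$. For (ii), Kirchberg algebras are $\Z$-stable \cite{JS99}, and the class is induced by a unital embedding \cite[Chapter 8]{Ror02}. For (iii), the kernel of an expectation would be a fourth closed bimodule. If $u$ normalizes $\psi(A)$, then $\psi(A)u$ is a nonzero closed bimodule, so it contains $1$.
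\end{proof}

\begin{rmk}\label{R:Q2}
The canonical copy $C^*(s_1,s_2)$ of $\mathcal O_2$ in $\mathcal Q_2=C^*(u,s_2)$, where $s_1=us_2$, does have to be moved. Represent $\mathcal Q_2$ on $\ell^2(\mathbb Z)$ by $ue_k=e_{k+1}$ and $s_2e_k=e_{2k}$. The projection $p$ onto $\ell^2(\mathbb Z_{\ge0})$ commutes with $s_1$ and $s_2$, while $[p,u]=\langle\,\cdot\,,e_{-1}\rangle e_0$. As $s_1^*e_{-1}=e_{-1}$, the element $u(1-s_1)$ commutes with $p$. If it belonged to $\mathcal O_2$, then so would its image $u(1+s_1)$ under a gauge automorphism, and hence so would $u$. Therefore $\mathcal O_2\subsetneq\{p\}'\cap\mathcal Q_2\subsetneq\mathcal Q_2$.
\end{rmk}

\section{Tight $\mathrm{II}_1$ factors and their maximal subalgebras}

We turn to Theorem \ref{T:B}. The first subsection removes the coarse part, the second proves the one-step estimate, and the third carries out the recursive constructions.

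\subsection{Removing the coarse part}

Say that $M$ is \emph{$m$-thin} if there are hyperfinite von Neumann subalgebras $B_0,B_1$ and vectors $\xi_1,\dots,\xi_m$ such that the sets $B_0\xi_jB_1$ span a dense subspace of $L^2(M)$. Thus $M$ is weakly thin when it is $m$-thin for some $m$.

\begin{lem}\label{L:amplify}
Suppose that $M$ is $m$-thin over $B_0$ and $B_1$, and let $k\ge1$.
\begin{enumerate}
\item[(i)] If $m\le k^2$, then $M_k(M)$ is $1$-thin over $M_k(B_0)$ and $M_k(B_1)$.
\item[(ii)] If $q\in M$ is a projection of trace $1/k$, then $qMq$ is $mk^2$-thin.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), take a matrix having all the $\xi_j$ among its entries.

For (ii), enlarge the atomic parts so that $B_0$ and $B_1$ are diffuse. Each $B_i$ is then the direct sum of a type $\mathrm{II}_1$ algebra and an algebra with diffuse center. Split the unit of the first summand into $k$ equivalent projections, and the unit of the second into $k$ central projections of equal trace. Adding one projection from each gives $q_i\in B_i$ of trace $1/k$ such that $q_iB_i$ is generated by $k$ elements as a left $q_iB_iq_i$-module. Hence $q_0L^2(M)q_1$ is generated by $mk^2$ vectors over $q_0B_0q_0$ and $q_1B_1q_1$. Now conjugate $q_0$ and $q_1$ to $q$.
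\end{proof}

\begin{prop}\label{P:nocoarse}
If $M$ is $1$-thin and not hyperfinite, then some pair in $M$ has no coarse part.
\end{prop}

\begin{proof}
\emph{Step 1: a generic pair.} Give the set of pairs the complete metric in which two pairs are within $2^{-n}$ exactly when they agree on $\A_n$. For finite $S\subset L^2(M)$ and $\eps>0$, consider the open set of pairs $\theta$ for which some $\xi\in L^2(M)$ satisfies
\begin{equation}\label{E:cyclic}
\dist(\zeta,\pi_\theta(\CC)\xi)<\eps\qquad(\zeta\in S).
\end{equation}
This set is dense. Indeed, fix $\theta$ and $n$. After conjugating $\theta_1$ by a unitary $u$ and replacing $S$ by $Su^*$, we may assume that $\theta_0(\A_n)=\theta_1(\A_n)=D$. By Lemma \ref{L:amplify}, $L^2(M)$ has a cyclic vector $\xi$ over $D\otimes B_0$ and $D\otimes B_1$, for some hyperfinite $B_i\subset D'\cap M$. Any finite subset of $B_i$ can be approximated in $\|\cdot\|_2$, without increasing norms, by elements of a dyadic subfactor $E_i\subset D'\cap M$. For good enough approximations, \eqref{E:cyclic} holds for any extensions of the $\theta_i|_{\A_n}$ whose ranges contain $D\otimes E_i$.

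For $\zeta\in L^2(M)$ and $\rho\in Q_*$, the function $\theta\mapsto\|\sigma_{\theta,\zeta}-\rho|_{\CC}\|$ is lower semicontinuous, so its points of continuity are comeager. Both $L^2(M)$ and $Q_*$ are separable, and these functions depend continuously on $(\zeta,\rho)$, uniformly in $\theta$. By Baire's theorem, we can fix a pair $\theta$ at which all of them are continuous, and for which \eqref{E:cyclic} is solvable for all $S$ and $\eps$.

Let $z$ be the projection onto the coarse part of $\theta$, and let $d$ be its multiplicity. By \eqref{E:cyclic}, $z$ is a strong limit of projections onto cyclic $Q$-submodules. These have dimension at most one, so $d\le1$. Suppose, for a contradiction, that $d>0$.

Choose increasing projections $p_k\in1\otimes\A_k^{\op}$ whose supremum $p\in Q$ has trace $d$. Identify the coarse part with $L^2(Q)p$, and let $\xi\in L^2(M)$ correspond to $p$. Define
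\[
v(x)=z(x\xi)\qquad(x\in M).
\]
As $\pi_\theta(p_k)$ commutes with $x$ and $z$, we have $v(x)\in L^2(pQp)$. We view $\A$ as $\A\otimes1\subset Q$, which commutes with $p$. Then $v$ is linear, and
\begin{equation}\label{E:v}
v(1)=p,\qquad\|v(x)\|_2\le\|x\|,\qquad v(\theta_0(a)x)=av(x)\quad(a\in\A).
\end{equation}

\emph{Step 2: $v$ almost preserves unitaries.} Put $N_n=\theta_0(\A_n)'\cap M$, and let $w_n\in\U(N_n)$ be arbitrary. The pairs $(w_n^*\theta_0(\cdot)w_n,\theta_1)$ converge to $\theta$, and their functionals at $\xi$ are $\sigma_{\theta,w_n\xi}$. Continuity at $\theta$, for $\zeta=\xi$ and $\rho=\tr(\,\cdot\,p)$, gives $\|\sigma_{\theta,w_n\xi}-\sigma_{\theta,\xi}\|\to0$. Cutting by the central projection $z$, we get
\[
\|v(w_n)v(w_n)^*-p\|_1\to0 .
\]
By the Powers--St{\o}rmer inequality and polar decomposition, the $\|\cdot\|_2$-distance from $v(w_n)$ to $\U(pQp)$ tends to zero. Fix $\delta>0$ with $\delta+24\sqrt\delta<\sqrt d/4$. As the $w_n$ were arbitrary, we can fix $n$ such that
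\begin{equation}\label{E:unitary}
\dist_{\|\cdot\|_2}\big(v(w),\U(pQp)\big)<\delta\qquad\text{for all }w\in\U(N_n).
\end{equation}

\emph{Step 3: $v$ is almost right modular.} Let $x\in N_n$ be a self-adjoint contraction, and put $t=\sqrt\delta$. Applying \eqref{E:unitary} to $e^{\pm itx}$ gives $u_\pm\in\U(pQp)$ with
\[
\|u_\pm-p\mp itv(x)\|_2\le\delta+t^2/2=\tfrac32\delta .
\]
Taking real parts shows that $\pm t\operatorname{Im}v(x)$ is within $\frac32\delta$ of the positive element $p-\operatorname{Re}u_\pm$. So the positive and negative parts of $t\operatorname{Im}v(x)$ both have $2$-norm at most $\frac32\delta$, and $\|\operatorname{Im}v(x)\|_2\le3\sqrt\delta$. It follows that
\[
\|v(w^*)-v(w)^*\|_2\le12\sqrt\delta\qquad(w\in\U(N_n)).
\]
Let $a$ be a unitary in $\A\cap\A_n'$. By \eqref{E:v}, $v(\theta_0(a)^*w^*)^*=v(w^*)^*a$. Using the last estimate for both $w\theta_0(a)$ and $w$, we obtain
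\begin{equation}\label{E:modular}
\|v(w\theta_0(a))-v(w)a\|_2\le24\sqrt\delta\qquad(w\in\U(N_n)).
\end{equation}

\emph{Step 4: amenability.} For $k>n$, let $e_k$ be the projection of $L^2(M)$ onto the finite-dimensional space $\CC_kp_k\subset L^2(Q)p$. These projections increase to $z$. Let $\mathcal G_k$ be the compact group of all $g=a_0a\otimes b$ with $a_0\in\U(\A_n)$, $a\in\U(\A_k\cap\A_n')$ and $b\in\U(\A_k^{\op})$.

Fix $w\in\U(N_n)$, acting on $L^2(M)$ by left multiplication. It commutes with $\pi_\theta(a_0\otimes b)$, so
\[
zw(gp)=(a_0\otimes b)\,v(w\theta_0(a)).
\]
On $L^2(Q)p$, the projection $e_k$ commutes with left multiplication by $a_0\otimes b$ and with right multiplication by $a$. Hence \eqref{E:modular} gives
\[
\|e_kw(gp_k)\|_2\ge\|e_kv(w)\|_2-24\sqrt\delta-\|p-p_k\|_2\qquad(g\in\mathcal G_k).
\]
By \eqref{E:unitary}, the right side exceeds $\frac34\sqrt d$ for large $k$. The group $\mathcal G_k$ spans the matrix algebra $\CC_k$. By Schur orthogonality, the average of the rank-one projections onto the vectors $gp_k$ is $e_k/\Tr(e_k)$. So, for large $k$,
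\[
\frac{\Tr(e_kwe_kw^*)}{\Tr(e_k)}=\int_{\mathcal G_k}\frac{\|e_kw(gp_k)\|_2^2}{\|p_k\|_2^2}\,dg\ge\frac12 .
\]
Testing on the Hilbert--Schmidt operators $e_k$, we see that every average $\Sigma=\frac1L\sum_iw_i\otimes\overline{w_i}$ with $w_i\in\U(N_n)$ has norm at least $\frac12$. Each power $(\Sigma^*\Sigma)^l$ is again such an average, so $\|\Sigma\|=1$. By Theorem \ref{T:Connes}, $N_n$ is hyperfinite, and hence so is $M$. This contradiction shows that $d=0$.
\end{proof}

\subsection{Linking two vectors}

We will use the absence of a coarse part through a local condition; compare \cite[Proposition 2.7]{Pop21b}.

\begin{defn}
A $\mathrm{II}_1$ factor $N$ is \emph{concentrated} if, for every finite $S\subset N$ and $\eps>0$, there are dyadic subfactors $E_0,E_1\subset N$ and a positive contraction $P\in E_0\otimes E_1^{\op}$ such that
\[
(\tau\otimes\tau)(P)<\eps,\qquad\langle Pm,m\rangle>\|m\|_2^2-\eps\quad(m\in S).
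\]
\end{defn}

\begin{lem}\label{L:corner}
If $M$ has a pair with no coarse part, then every dyadic corner of $M$ has such a pair and is concentrated.
\end{lem}

\begin{proof}
Let $M=D\otimes N$. After unitary conjugation, the two hyperfinite subfactors are $D\otimes R_0$ and $D\otimes R_1$ with $R_i\subset N$. If $\zeta\in L^2(N)$ is in the coarse part over $R_0,R_1$, then $1\otimes\zeta$ is in the coarse part of $L^2(M)$, so $\zeta=0$. The corresponding representation of $\CC$ on $L^2(N)$ is therefore disjoint from the trace representation. Kaplansky's density theorem, applied to their direct sum, gives the required $P$ in some $\CC_k$.
\end{proof}

\begin{lem}\label{L:marginal}
Suppose that all dyadic corners of $N$ are concentrated. Let $(m_i)$ be a finite family in $N$, and let $\eps>0$. There are a dyadic subfactor $E\subset N$ and a positive contraction $P\in E\otimes E^{\op}$ with
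\[
\|(\tau\otimes\id)(P)\|\le\eps,\qquad\|(\id\otimes\tau)(P)\|\le\eps,\qquad\sum_i\langle Pm_i,m_i\rangle\ge\frac16\sum_i\|m_i\|_2^2 .
\]
\end{lem}

\begin{proof}
Assume $\sum_i\|m_i\|_2^2=1$. If $\sum_i|\tau(m_i)|^2\ge\frac15$, take $E$ large and $P=\int_{\U(E)}u\otimes u^*\,du$. This operator is the expectation onto $E'\cap N$, and both of its slices equal $(\dim E)^{-1}$.

Suppose instead that $\sum_i|\tau(m_i)|^2<\frac15$. A projection $q$ of trace $\frac12$ that is free from $m$ satisfies $\|qm(1-q)\|_2^2=\frac14(\|m\|_2^2-|\tau(m)|^2)$. So Theorem \ref{T:Popa} gives a projection $q\in N$ of trace $\frac12$ with $\sum_i\|qm_i(1-q)\|_2^2>\frac15$.

Write $N=M_2(N_1)$ with $q=e_{11}$. Apply concentration of $N_1$ to the $(1,2)$ entries of the $m_i$, obtaining $P_1\in E_0\otimes E_1^{\op}$. After enlarging one of the $E_i$, we have $E_1=uE_0u^*$ for a unitary $u$. Put $E=\operatorname{diag}(1,u)M_2(E_0)\operatorname{diag}(1,u^*)$. The map $P_0:m\mapsto e_{12}\otimes P_1(m_{12})$ is a positive contraction in $E\otimes E^{\op}$. For any $\gamma>0$, we can thus arrange that $(\tau\otimes\tau)(P_0)<\gamma$ and $\sum_i\langle P_0m_i,m_i\rangle>\frac15$.

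Let $q_0$ and $q_1$ be the spectral projections for $[0,\eps]$ of $(\id\otimes\tau)(P_0)$ and $(\tau\otimes\id)(P_0)$. Then $P=(q_0\otimes q_1)P_0(q_0\otimes q_1)$ has both slices bounded by $\eps$. Since $\tau(1-q_j)\le\gamma/\eps$, we have $\|q_0m_iq_1-m_i\|_2\to0$ as $\gamma\to0$. So $P$ works for small $\gamma$.
\end{proof}

For a dyadic subfactor $D\subset M$ and $\xi,\eta\in L^2(M)$, put
\[
\Phi_D(\xi,\eta)=\sup\{|\langle T\xi,\eta\rangle|:T\in D\otimes D^{\op},\ \|T\|\le1\}.
\]
The following estimate is the key ingredient of Theorem \ref{T:B}.

\begin{prop}\label{P:link}
Suppose that all dyadic corners of $M$ are concentrated. Let $D\subset M$ be a dyadic subfactor, and let $\xi,\eta\in L^2(M)$ be orthogonal to $D$. Then some dyadic subfactor $\widetilde D\supset D$ satisfies
\[
\Phi_{\widetilde D}(\xi,\eta)\ge10^{-5}\|\xi\|_2\|\eta\|_2 .
\]
\end{prop}

\begin{proof}
Let $f$ be the supremum of $\Phi_{\widetilde D}(\xi,\eta)$ over all dyadic $\widetilde D\supset D$. As $f$ is continuous in $(\xi,\eta)$, it suffices to prove that $f\ge1/27648$ when $\xi,\eta\in M$ and $\|\xi\|_2=\|\eta\|_2=1$. Write $M=D\otimes N$, fix an orthonormal basis $(e_\alpha)$ of $L^2(D)$, and expand
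\[
\xi=\sum_\beta e_\beta\otimes\xi_\beta,\qquad\eta=\sum_\alpha e_\alpha\otimes\eta_\alpha,\qquad\tau(\xi_\beta)=\tau(\eta_\alpha)=0 .
\]

\emph{Step 1: the perturbations.} The elements $\sum_\alpha\eta_\alpha^*\eta_\alpha$ and $\sum_\beta\xi_\beta\xi_\beta^*$ have trace one. By Dixmier's averaging theorem, there are finitely many $g_i\in N$ such that
\begin{equation}\label{E:Dixmier}
\frac12\le\sum_{\alpha,i}g_i^*\eta_\alpha^*\eta_\alpha g_i\le2,\qquad\sum_{\beta,i}g_i\xi_\beta\xi_\beta^*g_i^*\le2,
\end{equation}
and both sums have trace one. Indeed, if the unitaries $u_s$ average the first element and the unitaries $u'_t$ average the second, take the products $u_su'_t$, divided by the square root of their number. The elements $m_{\alpha i\beta}=\eta_\alpha g_i\xi_\beta$ then satisfy $\sum\|m_{\alpha i\beta}\|_2^2\ge\frac12$.

Let $J$ be the number of pairs $(\alpha,i)$, and let $0<\eps\le1/J$. Lemma \ref{L:marginal} gives a dyadic $E\subset N$ and a positive contraction $P=\sum_ja_j\otimes b_j\in E\otimes E^{\op}$, with slices bounded by $\eps$, such that
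\begin{equation}\label{E:mass}
\sum_{\alpha,i,\beta}\langle Pm_{\alpha i\beta},m_{\alpha i\beta}\rangle\ge\frac1{12}.
\end{equation}
Theorem \ref{T:Popa}, applied to $E'\cap N$, gives a hyperfinite subfactor $R$ with $E\subset R\subset N$ and $R'\cap N=\mathbb C$. Choose a $^*$-free circular family $\{c_{\alpha i}\}\cup\{d_{\beta i}\}$ in $R^\omega$ that is $^*$-free from $N$, and put
\[
h=\sum_{\alpha,i}c_{\alpha i}\eta_\alpha g_i,\qquad h'=\sum_{\beta,i}d_{\beta i}^*\xi_\beta^*g_i^* .
\]
By \eqref{E:Dixmier} and Lemma \ref{L:circular}(i), $\|h\|\le3$ and $\|h'\|\le3$.

\emph{Step 2: the test operator.} Define $T$ on $L^2(D)\otimes L^2(N^\omega)$ by
\[
T(e_\beta\otimes\zeta)=\sum_{\alpha,i}e_\alpha\otimes P(c_{\alpha i}^*\zeta)\,d_{\beta i}.
\]
We claim that
\begin{equation}\label{E:test}
|\langle T(w\xi w^*),w\eta w^*\rangle|\le4f\qquad(w\in\U(N^\omega)).
\end{equation}
With an auxiliary orthonormal family $(o_{\alpha i\beta})$, we have $T=Y^*X$, where
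\begin{align*}
X(e_\beta\otimes\zeta)&=\sum_{\alpha,i}o_{\alpha i\beta}\otimes P^{1/2}(c_{\alpha i}^*\zeta),\\
Y(e_\alpha\otimes\zeta)&=\sum_{\beta,i}o_{\alpha i\beta}\otimes P^{1/2}(\zeta d_{\beta i}^*).
\end{align*}
Here $X$ is a matrix over $R^\omega\otimes E^{\op}$, whose norm is that of the row $(c_{\alpha i}P^{1/2})_{\alpha,i}$. Lemma \ref{L:circular}(i), with coefficients $P^{1/2}\otimes e_{1l}\in N\otimes E^{\op}\otimes M_J$, gives $\|X\|\le1+\sqrt{J\eps}\le2$. Likewise, $Y$ is a matrix over $E\otimes(R^\omega)^{\op}$, and the same argument in the opposite algebra gives $\|Y\|\le2$.

Represent $w$ by unitaries $w_n\in N$, and represent $X$ and $Y$ by matrices $X_n$ and $Y_n$ of norm at most $2$. By applying conditional expectations, we may assume that their entries lie in $E_n\otimes E^{\op}$ and $E\otimes E_n^{\op}$, for dyadic subfactors $E\subset E_n\subset R$. Then $Y_n^*X_n\in(D\otimes E_n)\otimes(D\otimes E_n)^{\op}$, so
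\[
|\langle X_n(w_n\xi w_n^*),Y_n(w_n\eta w_n^*)\rangle|\le4\,\Phi_{D\otimes w_n^*E_nw_n}(\xi,\eta)\le4f .
\]
Taking the limit along $\omega$ proves \eqref{E:test}.

\emph{Step 3: an upper bound.} Write $\Delta_x\zeta=x\zeta-\zeta x$. For self-adjoint $x,y\in N^\omega$, consider the entire function
\[
G(s,t)=\langle e^{-it\Delta_y}e^{-is\Delta_x}Te^{is\Delta_x}e^{it\Delta_y}\xi,\eta\rangle .
\]
It has exponential type at most $4\|x\|$ in $s$ and at most $4\|y\|$ in $t$, and it is bounded by $4f$ on $\mathbb R^2$ by \eqref{E:test}. Bernstein's inequality states that if an entire function of exponential type at most $\lambda$ is bounded by $C$ on $\mathbb R$, then its derivative is bounded there by $\lambda C$. Using it in each variable, we get
\[
|\langle[[T,\Delta_x],\Delta_y]\xi,\eta\rangle|=|\partial_s\partial_tG(0,0)|\le64f\|x\|\|y\| .
\]
Splitting $h$ and $h'$ into real and imaginary parts, we conclude that
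\begin{equation}\label{E:upper}
|\Lambda|\le2304f,\qquad\text{where }\Lambda\coloneqq\langle[[T,\Delta_h],\Delta_{h'}]\xi,\eta\rangle .
\end{equation}

\emph{Step 4: a lower bound.} The commutator of the map $\zeta\mapsto x\zeta y$ with $\Delta_h$ is $\zeta\mapsto[x,h]\zeta y+x\zeta[y,h]$. Hence $\Lambda$ is a signed sum of sixteen terms. Each is obtained from
\[
\sum_{\alpha,i,\beta}\sum_j\tau\big(\eta_\alpha^*\;\square_1\;a_jc_{\alpha i}^*\;\square_2\;\xi_\beta\;\square_3\;b_jd_{\beta i}\;\square_4\big)
\]
by placing $h$ in one box and $h'$ in one box, and deleting the empty boxes. When they share a box, their order will not matter below.

Expand $h$ and $h'$, and write each resulting word around a circle. It contains exactly one letter of each of the types $c^*$, $c$, $d$, $d^*$. Join $c^*$ to $c$, and $d$ to $d^*$, by chords. By Lemma \ref{L:circular}(ii), the trace of the word vanishes if the chords cross or if the ends of a chord have different indices. Otherwise, it is the product of the traces of the three words in $N$ that the chords cut out. There are four cases.
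\begin{enumerate}
\item[(a)] Suppose $h$ is in $\square_3$. The arc from $c^*$ to $c$ consists of $\xi_\beta$ and possibly $h'$. If it contains $h'$, the chords cross. If not, we get the factor $\tau(\xi_\beta)=0$. So the term vanishes.
\item[(b)] Suppose $h'$ is in $\square_1$. The arc from $d$ to $d^*$ consists of $\eta_\alpha^*$ and possibly $h$, and the term vanishes in the same way.
\item[(c)] Suppose $h$ is in $\square_1$ or $\square_4$, or $h'$ is in $\square_2$ or $\square_3$. Then one of the chords separates $a_j$ from $b_j$. Each word contributes either $0$ or $\tau(a_jx)\tau(b_jy)\tau(z)$. Here $x,y,z$ do not depend on $j$, and they are products of at most six of the elements $\xi_\beta,\eta_\alpha,g_i$ and their adjoints. As $P\ge0$,
\[
\Big|\sum_j\tau(a_jx)\tau(b_jy)\Big|=|(\tau\otimes\tau)(P(x\otimes y))|\le\eps\|x\|\|y\| .
\]
So these terms contribute at most $C\eps$ in total, where $C$ depends only on the families $(\xi_\beta)$, $(\eta_\alpha)$ and $(g_i)$.
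\item[(d)] The only remaining term has $h$ in $\square_2$ and $h'$ in $\square_4$. Its sign is positive, and it equals
\[
\sum_{\alpha,i,\beta}\sum_j\tau(\eta_\alpha^*a_j\eta_\alpha g_i\xi_\beta b_j\xi_\beta^*g_i^*)=\sum_{\alpha,i,\beta}\langle Pm_{\alpha i\beta},m_{\alpha i\beta}\rangle .
\]
\end{enumerate}
By \eqref{E:mass} and \eqref{E:upper}, $2304f\ge\frac1{12}-C\eps$. Neither $f$ nor $C$ depends on $\eps$, so $f\ge1/27648$.
\end{proof}

\subsection{Tightness and maximal hyperfinite subalgebras}

\begin{theo}\label{T:factor}
For a separable $\mathrm{II}_1$ factor $M$, conditions \textup{(i)--(iv)} of Theorem \ref{T:B} are equivalent to each other and to
\begin{enumerate}
\item[(v)] every dyadic corner of $M$ is concentrated.
\end{enumerate}
A subfactor as in \textup{(iv)} is a maximal von Neumann subalgebra of $M$.
\end{theo}

\begin{proof}
Lemma \ref{L:corner} gives (ii)$\Rightarrow$(v). If $M$ is hyperfinite, then all five conditions hold: take $R_0=R_1=M$ in (i)--(iii), and a subfactor of index $2$ in (iv). So assume that $M$ is not hyperfinite.

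Under (iii), $M$ is $1$-thin, and under (iv) it is $2$-thin. Thus each implies (i).

(i)$\Rightarrow$(ii). By Lemma \ref{L:amplify}, some $M_{2^n}(M)$ is $1$-thin. Apply Proposition \ref{P:nocoarse} to it, and return to $M$ by Lemma \ref{L:corner}.

(v)$\Rightarrow$(iv). Let $(\xi_n,\eta_n)_{n\ge1}$ be dense in $L^2(M)\times L^2(M)$, and put $D_0=\mathbb C$. Given $D_{n-1}$, let $\xi_n'$ and $\eta_n'$ be the components of $\xi_n$ and $\eta_n$ orthogonal to it. By Proposition \ref{P:link}, choose a dyadic $D_n\supsetneq D_{n-1}$ with
\[
\Phi_{D_n}(\xi_n',\eta_n')\ge10^{-5}\|\xi_n'\|_2\|\eta_n'\|_2 .
\]
Then $R=(\bigcup_nD_n)''$ is a hyperfinite subfactor, so $R\neq M$. Let $\xi$ and $\eta$ be unit vectors orthogonal to $R$. We have $\|\xi_n'-\xi\|_2\le\|\xi_n-\xi\|_2$, and similarly for $\eta$. Hence $\Phi_{D_n}(\xi,\eta)>0$ when $(\xi_n,\eta_n)$ is close enough to $(\xi,\eta)$. Thus $L^2(M)\ominus L^2(R)$ does not contain two orthogonal nonzero subbimodules, and it is irreducible.

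(v)$\Rightarrow$(iii). Let $(\xi_n,\eta_n)$ be a dense sequence of pairs of unit vectors. We build two increasing sequences of dyadic subfactors. Suppose that at stage $n$ we have subfactors $D$ and $uDu^*$, with $u\in\U(M)$. The factor $D'\cap M$ contains unitaries tending weakly to zero. Multiplying $u$ on the right by one of them leaves $uDu^*$ unchanged, and makes the components of $\xi_nu$ and $\eta_nu$ in $D$ as small as we wish. So Proposition \ref{P:link} gives $\widetilde D\supsetneq D$ with $\Phi_{\widetilde D}(\xi_nu,\eta_nu)>10^{-6}$. Equivalently, some contraction $T\in\widetilde D\otimes(u\widetilde Du^*)^{\op}$ satisfies $|\langle T\xi_n,\eta_n\rangle|>10^{-6}$. Continue with $\widetilde D$ and $u\widetilde Du^*$. The two sequences generate hyperfinite subfactors $R_0$ and $R_1$. As before, $L^2(M)$ is irreducible over them, so $R_0\vee R_1^{\op}=\mathcal B(L^2(M))$.

Finally, if $R$ is as in (iv) and $R\subset L\subset M$ is a von Neumann algebra, then $L^2(L)\ominus L^2(R)$ is a subbimodule. Hence $L=R$ or $L=M$.
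\end{proof}

\begin{cor}\label{C:examples}
Let $M$ be a separable $\mathrm{II}_1$ factor. Suppose that $M$ has a Cartan subalgebra, or has property $\Gamma$, or is the tensor product of a weakly thin $\mathrm{II}_1$ factor with another $\mathrm{II}_1$ factor. Then $M$ is tight and has a hyperfinite subfactor that is a maximal von Neumann subalgebra.
\end{cor}

\begin{proof}
If $A$ is a Cartan subalgebra, then $A\vee A^{\op}$ is maximal abelian in $\mathcal B(L^2(M))$ \cite{FM77}. It therefore has a cyclic vector, and (i) holds.

Property $\Gamma$ passes to dyadic corners. It provides partitions of unity $q_1,\dots,q_{2^n}$ into projections of equal trace that almost commute with a given finite set \cite{Dix69}. Then $P=\sum_iq_i\otimes q_i$ has trace $2^{-n}$ and verifies (v).

In the last case, $L^2(M_1\,\overline\otimes\,M_2)$ is a multiple of $L^2(M_1)$ as an $M_1$-bimodule. So (ii) passes from $M_1$ to $M$.
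\end{proof}

Popa showed that in a free group factor, every pair of hyperfinite subfactors has a coarse part of infinite multiplicity \cite[Theorem 2.9]{Pop21b}. This behavior is the only alternative to tightness.

\begin{cor}
If a separable $\mathrm{II}_1$ factor $M$ is not tight, then every pair of hyperfinite subfactors of $M$ has a coarse part of infinite multiplicity.
\end{cor}

\begin{proof}
A coarse part of finite multiplicity is finitely generated. On its complement, $R_0\vee R_1^{\op}$ is properly infinite, because $\CC$ has a unique trace. A properly infinite von Neumann algebra on a separable Hilbert space has a cyclic vector. So $M$ would be weakly thin, and hence tight.
\end{proof}

\begin{rmk}
Theorem \ref{T:Cstar} fails without $\Z$-stability of $B$. The algebra $\Z$ embeds unitally in $C_r^*(\mathbb F_\infty)$ \cite[Section 4]{TW14}, but an embedding with only three closed bimodules would make $L(\mathbb F_\infty)$ weakly thin. This argument concerns bimodules only. We do not know whether $\Z$ can be a maximal $C^*$-subalgebra of $C_r^*(\mathbb F_\infty)$, or whether a free group factor has a hyperfinite maximal von Neumann subalgebra.
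\end{rmk}

\end{document}
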